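# The Sobolev Stability Threshold of 2D Viscoelastic Couette Flow in the Elasto-Inertial Limit

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Oldroyd-B equations without stress diffusion on $\mathbb T\times\mathbb R$ near Couette flow, as the Reynolds number and the Weissenberg number $\mathit{Wi}$ tend to infinity at a fixed ratio. We prove asymptotic stability for Sobolev perturbations of size $c/(\mathit{Wi}\log \mathit{Wi})$. The estimate is uniform down to zero solvent viscosity and thus includes the upper convected Maxwell fluid. Conversely, velocity perturbations of size $1/\mathit{Wi}$ can change the conformation tensor by a relative amount of order one. In this sense the threshold exponent is exactly $1$.

**Contents.** 1. Introduction. 2. Linear Stability. 3. Sobolev Stability for the Nonlinear System. 4. Optimality of the Exponent. A. Construction of the Weights. B. Local Wellposedness.

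## 1. Introduction

The Oldroyd-B equations
$$
\begin{aligned}
\partial_tV+V\cdot\nabla V+\nabla\Pi&=\nu\Delta V+\nabla\cdot T,\qquad \nabla\cdot V=0,\\
\partial_tT+V\cdot\nabla T&=(\nabla V)T+T(\nabla V)^\top-\mu(T-\gamma\mu^2I)
\end{aligned}\tag{1.1}
$$
describe the velocity $V$ and the symmetric polymer stress $T$ of a dilute polymer solution. Here $(x,y)\in\mathbb T\times\mathbb R$ and $(\nabla V)_{ij}=\partial_jV_i$. In terms of the Reynolds number, the Weissenberg number and the solvent fraction $\beta\in[0,1)$,
$$
\nu=\frac{\beta}{\mathit{Re}},\qquad \mu=\frac1{\mathit{Wi}},\qquad \gamma=(1-\beta)\frac{\mathit{Wi}}{\mathit{Re}} .
$$
The conformation tensor is $\mathsf C=T/(\gamma\mu^2)$. For $\beta=0$ one obtains the upper convected Maxwell fluid, which is quasilinear and has no smoothing. Couette flow is the stationary solution
$$
V_s=ye_1,\qquad T_s=\gamma\begin{pmatrix}2+\mu^2&\mu\\ \mu&\mu^2\end{pmatrix}.
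$$
The ratio $\mathit{Wi}/\mathit{Re}$ depends only on the fluid and the length scale. Shearing a given fluid faster therefore sends $\mu\to0$ with $\gamma$ and $\nu/\mu$ fixed. We call this the elasto-inertial limit. Elasticity and inertia together can sustain turbulence [19], even in two dimensions [20], so one wants to know how fast the region of stability shrinks in this limit.

For the 2D Navier–Stokes equations, Couette flow is stable under Sobolev perturbations of size $\nu^{1/2}$ [1], and in fact of size $\nu^{1/3}$ [13, 21]. For magnetohydrodynamics (MHD) with a constant magnetic field, thresholds were obtained in [12, 3, 10, 11]. Our starting point is the work of Knobel [10] on small resistivity. There the shear damps the velocity and stretches the magnetic field. Knobel observed that the rotation between the two, his "circular movement", cancels these effects during a time $\nu^{-1}$ around the critical time, however small the resistivity is. He captured this by a cross term in the energy that is localized to that window.

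Much less is known for viscoelastic Couette flow. For the Maxwell fluid between walls and without inertia, Gorodtsov and Leonov [5] computed the spectrum and Renardy [18] proved linear stability. The classical energy method fails [4]. Binns and Wynn [2] proved global nonlinear stability in a channel for $\mathit{Wi}<1$ and small $\mathit{Re}$, under a condition that excludes $\beta=0$. A formal amplitude expansion of Morozov and van Saarloos [14] predicts a threshold that decreases with $\mathit{Wi}$. In unbounded shear, Page and Zaki [16] found vorticity waves and vorticity amplification in the linearized equations. We know of no earlier rigorous stability threshold as $\mathit{Re},\mathit{Wi}\to\infty$.

This paper determines the threshold exponent. The link with [10] is that the tension $T_{s,11}$ acts like a parallel magnetic field without resistivity, an analogy developed by Ogilvie and Proctor [15]. We fix $K\ge1$ and assume throughout that
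$$
0<\mu\le1,\qquad K^{-1}\le\gamma\le K,\qquad 0\le\nu\le K\mu .\tag{1.2}
$$
We write $\ell=\log(2+\mu^{-1})$ and pass to the unknowns
$$
v(t,x,y)=V(t,x+ty,y)-V_s,\qquad \tau(t,x,y)=T(t,x+ty,y)-T_s .
$$
Let $\nabla_t=(\partial_1,\partial_2)=(\partial_x,\partial_y-t\partial_x)$, $D=\partial_t+v\cdot\nabla_t$ and $L=e_1\otimes e_2$. From now on $T=T_s+\tau$. Then
$$
\begin{aligned}
Dv+v_2e_1+\nabla_t\pi&=\nu\Delta_tv+\nabla_t\cdot\tau,\qquad\nabla_t\cdot v=0,\\
D\tau+\mu\tau&=L\tau+\tau L^\top+(\nabla_tv)T+T(\nabla_tv)^\top .
\end{aligned}\tag{1.3}
$$

The eigenvalues of $T_s$ have sizes $1$ and $\mu^2$. Following [7], we measure the stress relative to the laminar one:
$$
\tau^\sharp=T_s^{-1/2}\tau T_s^{-1/2},\qquad |\tau^\sharp|\approx|\tau_{11}|+\mu^{-1}|\tau_{12}|+\mu^{-2}|\tau_{22}|.\tag{1.4}
$$
In particular $|\tau^\sharp|\lesssim|\mathsf C-\mathsf C_s|$. The relative distance from Couette flow is
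$$
\operatorname{dist}(t)=\|\nabla_tv(t)\|_{L^\infty}+\|\tau^\sharp(t)\|_{L^\infty}.
$$
We call an exponent $\lambda$ *stable* if, for small $\mu$, all data with $\|(v,\tau^\sharp)_{in}\|_{H^{N+1}}\le\mu^\lambda$ give global solutions, and $\sup_t\operatorname{dist}(t)\to0$ uniformly as $\mu\to0$. The Sobolev stability threshold is the infimum of the stable exponents.

The first result gives stability. A more detailed version is Theorem 3.1.

**Theorem 1.1.** *Let $N\ge7$. There is $c_0=c_0(K,N)>0$ such that, under (1.2), all data with $\nabla\cdot v_{in}=0$ and*
$$
\|(v,\tau^\sharp)_{in}\|_{H^{N+1}}=\varepsilon\le c_0\,\mu/\ell
$$
*give a unique global solution of (1.3). It satisfies*
$$
\sup_{t\ge0}\|(v,\tau)(t)\|_{H^N}\lesssim\varepsilon,\qquad \sup_{t\ge0}\operatorname{dist}(t)\lesssim\varepsilon/\mu,
$$
*and $\|(v,\tau)(t)\|_{L^\infty}\to0$ as $t\to\infty$.*

The second result shows that the factor $\mu^{-1}$ is attained.

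**Theorem 1.2.** *There are $\mu_0,\varepsilon_0,c,t_*\in(0,1)$, depending only on $K$, with the following properties. Assume (1.2) and $\mu\le\mu_0$, and let $v_{in}=-\varepsilon\nabla^\perp(e^{-y^2}\cos x)$ and $\tau_{in}=0$.*

1. *If $0<\varepsilon\le\varepsilon_0$, the solution exists on $[0,1]$ and*
$$\sup_{x,y}\mathsf C_{22}(t_*)\ge(1+c\,\varepsilon/\mu)^2,$$
*whereas $\mathsf C_{s,22}=1$.*
2. *If $\nu=0$ and $0<\varepsilon\le c\mu/\ell$, the vorticity $\omega=\nabla_t^\perp\cdot v$ satisfies $\|\omega(t)\|_{L^2}\ge c\,\varepsilon/\mu$ for some $t\le\mu^{-1}$.*

*Consequently $\lambda$ is stable if and only if $\lambda>1$, and the threshold equals $1$.*

The proof has to overcome four difficulties.

- **Stretching.** The shear stretches the elastic force $\nabla_t\cdot\tau$ during the whole relaxation time $\mu^{-1}$. We cancel this with a version of the cross term of [10]. By (1.2), the window $\nu^{-1}$ lasts at least a fixed fraction of the relaxation time, and afterwards relaxation takes over.
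- **The small stress components.** We need sharp bounds on $\tau_{12}$ and $\tau_{22}$, and direct estimates of their equations lose powers of $\mu$. We instead recover the stress algebraically from its divergence and its determinant, see (1.7).
- **No smoothing.** The quasilinear term is removed by a cubic correction of the energy, and all weights must commute with transport without loss of derivatives.
- **Echoes.** We control resonances between neighbouring modes by a weight of the type used by Wei and Zhang [21] and Knobel [11], modified so that its commutators need no viscosity.

We add some comments on the scope of the results.

- A factor $\ell$ separates the two theorems. We do not know whether it is necessary.
- Optimality refers to $\operatorname{dist}$, which includes the conformation tensor. Theorem 1.2 does not assert a transition to turbulence, and larger perturbations may still decay eventually.
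- The constant $K$ is arbitrary, so no condition like $\alpha>\frac12$ in [10] is imposed on the tension.
- Walls and three-dimensional perturbations are not treated.

Section 2 constructs a Lyapunov functional for the linearized system. Section 3 proves Theorem 1.1 by a bootstrap argument, and Section 4 proves Theorem 1.2.

### Notations and Conventions

Constants in $\lesssim$ and $\approx$ depend only on $K$ and $N$. We write $\langle z\rangle=(1+|z|^2)^{1/2}$, $z^\perp=(-z_2,z_1)$ and $\|\cdot\|=\|\cdot\|_{L^2}$. Repeated indices are summed. The $x$-average of $f$ is $f_=$, and $f_{\neq}=f-f_=$.

The Fourier transform is unitary, with variable $\xi=(k,\eta)$ and $\int d\xi=\sum_k\int d\eta$. Multipliers are identified with their symbols. We put
$$
\eta_t=\eta-kt,\quad \xi_t=(k,\eta_t),\quad p=|\xi_t|^2,\quad q=\xi_t\cdot T_s\xi_t,\quad a=\langle k,\mu\eta_t\rangle,
$$
$$
s=t-\frac\eta k,\qquad \sigma=\frac{\dot p}{2p}=\frac{s}{1+s^2},\qquad \theta=\mu+\frac1{\langle s\rangle},\qquad\vartheta=\mu+\frac1{\langle t\rangle}.
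$$
For $k=0$, functions of $s$ are replaced by their limits as $s\to\infty$. Since $q=\gamma[(1+\mu^2)k^2+(k+\mu\eta_t)^2]$,
$$
q\approx k^2+\mu^2\eta_t^2,\qquad \sqrt{q/p}\approx\theta,\qquad \dot q=\mu(\gamma\mu^2p-q),\qquad \frac{|\dot q|}q\lesssim\frac\mu{\langle\mu s\rangle}.\tag{1.5}
$$
We split frequency space into $\Omega_0=\{k=0,\ |\eta|\le\mu^{-1}\}$ and its complement $\Omega_1$, and set $\chi=\mathbf 1_{\Omega_1}$. On $\Omega_1$ we have $p\ge1$ and $q\approx a^2$.

### The adapted unknowns

Define
$$
g=\nabla_t\cdot\tau,\qquad J=\nabla_t^\perp\cdot g,\qquad\rho=\nabla_t\cdot g,\qquad d=\det T-\det T_s .
$$
The use of $g$ and $J$ goes back to [17, 9], and $J$ is the polymer torque of [16]. For the determinant see [8]. We have
$$
\begin{aligned}
Dg+\mu g&=g_2e_1+\partial_j(T_{jm}\partial_mv),\\
D\rho+\mu\rho&=\partial_i\tau_{jm}\,\partial_j\partial_mv_i,\\
Dd+2\mu d&=\gamma\mu^3\operatorname{tr}\tau .
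\end{aligned}\tag{1.6}
$$
The first two equations follow by taking the divergence of the stress equation twice. Each time, the commutator $[\partial_j,D]=(L+\nabla_tv)_{mj}\partial_m$ cancels one term on the right. The third equation is Jacobi's formula.

These quantities determine the stress through the identity
$$
q\hat\tau=-i\,(\hat g\otimes T_s\xi_t+T_s\xi_t\otimes\hat g)+\hat\rho\,T_s+\big(\hat d-\widehat{\det\tau}\big)\,\xi_t^\perp\otimes\xi_t^\perp .\tag{1.7}
$$
Indeed, both sides are symmetric and agree on $\xi_t$, so they differ by a multiple of $\xi_t^\perp\otimes\xi_t^\perp$. Contracting with $\operatorname{cof}T_s$ shows that this multiple vanishes, because $\operatorname{cof}T_s:\tau=d-\det\tau$ and $\operatorname{cof}T_s:\xi_t^\perp\otimes\xi_t^\perp=q$.

**On $\Omega_1$** we use
$$
w=\big(\sqrt{q/p}\;\hat\omega,\ \ p^{-1/2}\hat J,\ \ q^{-1/2}\hat\rho,\ \ \mu^{-2}\hat d\,\big).
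$$
Up to quadratic terms,
$$\partial_t\hat\omega=\hat J-\nu p\hat\omega,\qquad \partial_t\hat J=-q\hat\omega-\mu\hat J+i(k\hat g_1-\eta_t\hat g_2).$$
Insert $\hat g=-i(\hat J\xi_t^\perp+\hat\rho\,\xi_t)/p$ here, and the trace of (1.7) in the equation for $d$. With (1.5) this gives
$$
\begin{aligned}
\dot w_1&=\sqrt q\,w_2-\big(\sigma+\nu p-\tfrac{\dot q}{2q}\big)w_1+\mathcal N_1,\\
\dot w_2&=-\sqrt q\,w_1+(\sigma-\mu)w_2+rw_3+\mathcal N_2,\\
\dot w_3&=-\big(\mu+\tfrac{\dot q}{2q}\big)w_3+\mathcal N_3,\\
\dot w_4&=-\big(\mu-\tfrac{\dot q}q\big)w_4+\mu(n_2w_2+n_3w_3)+\mathcal N_4,
\end{aligned}\tag{1.8}
$$
where $r=\frac{1-s^2}{1+s^2}\sqrt{q/p}$ and $|n_2|+|n_3|\lesssim1$. Let $\mathbf e=i\xi_t^\perp/\sqrt p$ and $\mathcal Pf=\partial_j(\tau_{jm}\partial_mf)$. The $\mathcal N_j$ are the Fourier transforms of
$$
\begin{aligned}
\mathcal N_1&:\ -\sqrt q\;\mathbf e\cdot(v\cdot\nabla_tv), &
\mathcal N_2&:\ \mathbf e\cdot(\mathcal Pv-v\cdot\nabla_tg),\\
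\mathcal N_3&:\ q^{-1/2}(\partial_i\tau_{jm}\partial_j\partial_mv_i-v\cdot\nabla_t\rho),\quad &
\mathcal N_4&:\ -\mu^{-2}v\cdot\nabla_td-\tfrac{\gamma\mu p}{q}\det\tau .
\end{aligned}\tag{1.9}
$$

**On $\Omega_0$** we have $\hat v_2=0$, and we use
$$
w=\Big(\hat v_1,\ \ \frac{\hat\tau_{12}}{\sqrt\gamma\,\mu},\ \ \mu^{-2}\Big(\hat\tau_{22}+\frac{\widehat{\det\tau}}{T_{s,11}}\Big),\ \ \hat\tau_{11}-\frac2\mu\hat\tau_{12}\Big).
$$
Then $\mu^{-2}\hat d=\gamma w_4+T_{s,11}w_3$. We obtain the equations for $w_1,w_2,w_4$ from (1.3), and the one for $w_3$ from the equation for $d$:
$$
\begin{aligned}
\dot w_1&=i\sqrt\gamma\,\mu\eta\,w_2-\nu\eta^2w_1+\mathcal N_1,\\
\dot w_2&=i\sqrt\gamma\,\mu\eta\,w_1-\mu w_2+\gamma^{-1/2}\mu w_3+\mathcal N_2,\\
\dot w_3&=-\mu w_3+\mathcal N_3,\\
\dot w_4&=-\mu w_4+2\sqrt\gamma\,\mu w_2-2\mu w_3+\mathcal N_4 .
\end{aligned}\tag{1.10}
$$
Omitting the Fourier transform, the nonlinear terms are
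$$
\begin{aligned}
\mathcal N_1&=-\partial_2(v_{1,\neq}v_2),\\
\sqrt\gamma\,\mu\,\mathcal N_2&=\tau_{12}\partial_1v_1-v_2g_1+\tau_{22}\partial_2v_1-\det\tau/T_{s,11},\\
\mathcal N_4&=-\partial_2(v_2\tau_{11})+2\tau_{11}\partial_1v_1+2\tau_{12}\partial_2v_1-2\sqrt\gamma\,\mathcal N_2,\\
T_{s,11}\,\mathcal N_3&=-\mu^{-2}\partial_2(v_2d)-\gamma\mu\det\tau/T_{s,11}-\gamma\mathcal N_4 .
\end{aligned}\tag{1.11}
$$
For $\mathcal N_2$ we used $\partial_2\tau_{12}=g_1-\partial_1\tau_{11}$ and integrated by parts in $x$.

## 2. Linear Stability

In this section we set $\mathcal N=0$ in (1.8) and (1.10). Define
$$
\varphi(s)=\frac1{\langle s\rangle^2}+\frac\mu{\langle\mu s\rangle^2}+\frac1{\ell\langle s\rangle\langle\mu s\rangle}.
$$
The last summand is needed only for the nonlinear problem. We have
$$
\|\varphi\|_{L^1}\lesssim1,\qquad\varphi(s)\lesssim\frac1{\langle s\rangle\langle\mu s\rangle},\qquad\frac1{\langle s\rangle}\lesssim\ell\varphi(s)+\mu .\tag{2.1}
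$$
The longest waves of the mean flow decay slowly, so we also use
$$|w|_*^2=\min(1,|\xi|)^2|w_1|^2+|w_2|^2+|w_3|^2+|w_4|^2 .$$
On $\Omega_1$ this equals $|w|^2$.

**Proposition 2.1.** *There are Hermitian forms $Q=Q(t,\xi;w)\approx|w|^2$ and constants $c_2,C_0>0$, depending only on $K$, such that linear solutions satisfy*
$$
\frac{d}{dt}Q+c_2\mu|w|_*^2+\nu\chi p|w_1|^2\le C_0\varphi(s)Q .
$$
*In particular $|w(t)|\lesssim|w(t')|$ for $t\ge t'$.*

Two effects motivate the choice of $Q$.

### Elastic waves

The main part of (1.8) is
$$
\dot w_1=\sqrt q\,w_2-\sigma w_1,\qquad\dot w_2=-\sqrt q\,w_1+\sigma w_2 .
$$
Up to a sign, this is the ideal part of the linear system in [10], with $\sqrt q$ in place of the Alfvén frequency. Without the rotation, $w_2$ would grow like $\langle s\rangle$. With it, the term $2\sigma(|w_2|^2-|w_1|^2)$ in the energy balance is, to leading order, the time derivative of $2\sigma q^{-1/2}\Re(\bar w_1w_2)$.

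### Effect of viscosity and relaxation

Viscosity acts only on $w_1$. Through the cross term it produces the error $\nu\sigma^2(p/q)|w_2|^2$. In [10] the corresponding coefficient has size $\nu$, which forces a cutoff at $|s|\approx\nu^{-1}$. Here $q$ grows for $|s|\ge\mu^{-1}$, so the coefficient is $O(\nu\langle\mu s\rangle^{-2})$. Its time integral is bounded by (1.2).

### Proof of Proposition 2.1

Let $\delta$ be small and $C_1$ large. In this proof $C$ denotes constants independent of both.

*The region $\Omega_1$.* Put $u=q^{-1/2}w_1$, $m=\delta\mu-\frac{s}{\delta^{-2}+s^2}$ and
$$
Q=|w_1|^2+|w_2|^2+C_1|w_3|^2+\delta|w_4|^2+2\Re\big[\bar u\,(mw_2-rw_3)\big].\tag{2.2}
$$
Since $q\gtrsim1$, $|m|\le2\delta$ and $|r|\lesssim1$, this form is equivalent to $|w|^2$. From (1.8),
$$
\begin{aligned}
\tfrac d{dt}(|w_1|^2+|w_2|^2)&=2\sigma(|w_2|^2-|w_1|^2)+\big(\tfrac{\dot q}q-2\nu p\big)|w_1|^2-2\mu|w_2|^2+2r\Re(\bar w_2w_3),\\
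\tfrac d{dt}\Re(\bar uw_2)&=|w_2|^2-|w_1|^2-(\nu p+\mu)\Re(\bar uw_2)+r\Re(\bar uw_3),\\
\tfrac d{dt}\Re(\bar uw_3)&=\Re(\bar w_2w_3)-\big(\sigma+\nu p+\mu+\tfrac{\dot q}{2q}\big)\Re(\bar uw_3).
\end{aligned}\tag{2.3}
$$
The terms $r\Re(\bar w_2w_3)$ cancel in $\dot Q$. Let $\varphi_0=\langle s\rangle^{-2}+\mu\langle\mu s\rangle^{-1}$. Then $|m|+|r|\le C\theta$ and
$$
|\sigma+m-\delta\mu|+|\dot m|+|\dot r|+|\dot q|/q\le C_\delta\varphi_0 .
$$
The viscous cross terms are at most
$$
\nu p|w_1|^2+2\nu\frac pq\big(m^2|w_2|^2+r^2|w_3|^2\big),
$$
where $\frac pqm^2\le C\delta^2+C\langle\mu s\rangle^{-2}$ and $\frac pqr^2\le1$. Using $\nu\le K\mu$, we obtain
$$
\begin{aligned}
\dot Q+\nu p|w_1|^2\le{}&-\mu\big[2\delta|w_1|^2+(2-C\delta)|w_2|^2+(2C_1-C)|w_3|^2+2\delta|w_4|^2\big]\\
&+C\mu(|w_1|+|w_4|)(\delta|w_2|+|w_3|)+C_{\delta,C_1}\varphi_0|w|^2 .
\end{aligned}
$$
Choose $\delta$ small and then $C_1$ large. By Young's inequality the first two terms on the right sum to at most $-\delta\mu|w|^2$. Finally, $C_{\delta,C_1}\varphi_0\le\frac12\delta\mu+C'_{\delta,C_1}\varphi$.

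*The region $\Omega_0$.* Put
$$
Q=|w_1|^2+|w_2|^2+C_1|w_3|^2+\delta|w_4|^2+2\delta\frac{\eta}{\langle\eta\rangle^2}\Re(i\bar w_1w_2).\tag{2.4}
$$
The terms $i\sqrt\gamma\mu\eta$ conserve $|w_1|^2+|w_2|^2$, and
$$
\tfrac d{dt}\Re(i\bar w_1w_2)=\sqrt\gamma\mu\eta\,(|w_2|^2-|w_1|^2)-(\nu\eta^2+\mu)\Re(i\bar w_1w_2)+\gamma^{-1/2}\mu\Re(i\bar w_1w_3).
$$
The viscous cross term in $\dot Q$ is at most $\nu\eta^2|w_1|^2+\delta^2\nu|w_2|^2$. With $\tilde w_1=\eta w_1/\langle\eta\rangle$ we get
$$
\begin{aligned}
\dot Q\le{}&-\mu\big[2\delta\sqrt\gamma|\tilde w_1|^2+(2-C\delta)|w_2|^2+2C_1|w_3|^2+2\delta|w_4|^2\big]\\
&+C\delta\mu(|\tilde w_1|+|w_4|)(|w_2|+|w_3|)+C\mu|w_2||w_3| .
\end{aligned}
$$
For $\delta$ small and $C_1$ large this is at most $-c_2\mu|w|_*^2$. The last assertion of the proposition follows from (2.1) and Gronwall's lemma. ∎

## 3. Sobolev Stability for the Nonlinear System

Theorem 1.1 is contained in the following statement.

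**Theorem 3.1.** *Under the assumptions of Theorem 1.1, (1.3) has a unique solution in $L^\infty_{loc}([0,\infty);H^N)$. For some $c_1=c_1(K,N)>0$ and all $t\ge0$,*
$$
\begin{aligned}
\|(v,\tau)(t)\|_{H^N}+\mu\|(\nabla_tv,\tau^\sharp)(t)\|_{H^N}&\lesssim\varepsilon,\\
\|(v,\tau)_{\neq}(t)\|_{H^{N-1}}+\langle t\rangle\|v_2(t)\|_{H^{N-2}}&\lesssim e^{-c_1\mu t}\varepsilon,\\
\mu\int_0^\infty\|(\mu\nabla_tv,\tau)\|_{H^N}^2\,dt&\lesssim\varepsilon^2 .
\end{aligned}
$$
*Moreover $\|(v,\tau)(t)\|_{L^\infty}\to0$ as $t\to\infty$.*

The constant $c_1\in(0,1)$ is fixed in Subsection 3.1. We use the weights
$$
\Lambda(\xi)=\langle e^{c_1\mu t}k,\eta\rangle,\qquad b(\xi)=\langle k\rangle+\vartheta|\xi_t|,
$$
$$
\Theta(\xi)=\vartheta+\sum_{n\neq0}\frac{\Lambda(k-n,0)^{-3}}{\langle t-\eta/n\rangle},\qquad
h(\xi)=\varphi(t)+\sum_{n\neq0}\Lambda(k-n,0)^{-3}\varphi\big(t-\tfrac\eta n\big).
$$
Note that $h\ge\varphi(s)$. The nonlinear terms will act at the rate $\varepsilon\mu^{-1}\Theta$, while the damping has the rate $h+\mu$. The next lemma is proved in Appendix A.

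**Lemma 3.2 (Weights).** *Write $\zeta=\xi-\xi'$.*

*(a) We have $\theta|\xi_t|\lesssim a\lesssim b\lesssim\Lambda$ and*
$$
\vartheta+\theta\lesssim\Theta\lesssim\min(1,\vartheta\Lambda),\qquad\Theta(\xi)\lesssim\Lambda(\zeta)^4\Theta(\xi'),\qquad\Theta\lesssim\ell h+\mu .
$$

*(b) There is a real, even multiplier $A\approx\Lambda^N$ with*
$$
|\dot A/A|\lesssim\Theta,\qquad 2\dot A/A\le-(C_0+1)h+C_2c_1\mu\mathbf 1_{k\ne0},
$$
*where $C_2$ does not depend on $c_1$.*

*(c) Let $\mathcal A\in\{A\chi,A\chi\mathbf e\}$ and $l=0$, or let $\mathcal A=A\chi q^{-1/2}$ and $l=1$. If $\Lambda(\zeta)\le2\Lambda(\xi')$, then*
$$
a(\xi')^l\,b(\xi')\,|\mathcal A(\xi)-\mathcal A(\xi')|\lesssim\mu^{-1}\Theta(\xi')\Lambda(\xi')^N\Lambda(\zeta)^2 .
$$

We use the triangle inequalities for $a$ and $\Lambda$ freely. By (a), Young's inequality and $\|\Lambda^{-2}\|\lesssim1$,
$$
\|\Theta^{j}(f_1*f_2)\|\lesssim\|\Theta^jf_1\|\,\|\Lambda^4f_2\|\qquad\text{for }|j|\le\tfrac12 .\tag{3.1}
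$$

We collect all unknowns, each divided by its expected size, in the amplitude
$$
\mathcal U=\min(1,|\xi|)\,a|\hat v|+|\hat g_1|+\frac{|\hat g_2|}\theta+\frac{|\hat\rho|}a+\frac{|\hat d|}{\mu^2}+|\hat\tau_{11}|+\frac{|\hat\tau_{12}|}\theta+\frac{|\hat\tau_{22}|}{\mu\Theta},
$$
and set
$$
\mathcal U^+=\mathcal U+a|\hat v|,\qquad X=\|\Lambda^N\mathcal U^+\|,\qquad Y=\|\Theta^{1/2}\Lambda^N\mathcal U\|,\qquad W=Aw .
$$
The definitions give
$$
|W|_*\lesssim\Lambda^N\mathcal U,\qquad|W|\lesssim\Lambda^N\mathcal U^+ .\tag{3.2}
$$
Introduce the real functions
$$
U=A\chi\mathbf e\cdot v,\qquad Z=A\chi\mathbf e\cdot g,\qquad R=A\chi q^{-1/2}\rho,\qquad S=\mu^{-2}A\chi d,
$$
so that $\chi W=(\sqrt q\,\hat U,\hat Z,\hat R,\hat S)$. The energy and the dissipation are
$$
E=\int Q(W)\,d\xi+\int\tau\nabla_tU\cdot\nabla_tU\,dx\,dy,\qquad
\mathcal D=\int(h+\mu)|W|_*^2\,d\xi+\nu\|\sqrt{pq}\,U\|^2 .
$$

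By (1.9), $\chi A\mathcal N$ is the Fourier transform of
$$
\big(\sqrt q\,(F_1-v\cdot\nabla_tU),\ \ F_2-v\cdot\nabla_tZ+\mathcal PU,\ \ F_3-v\cdot\nabla_tR,\ \ F_4-v\cdot\nabla_tS\big),\tag{3.3}
$$
where
$$
\begin{aligned}
F_1&=-[A\chi\mathbf e,v\cdot\nabla_t]v,\\
F_2&=[A\chi\mathbf e,\mathcal P]v-[A\chi\mathbf e,v\cdot\nabla_t]g,\\
F_3&=A\chi q^{-1/2}(\partial_i\tau_{jm}\partial_j\partial_mv_i)-[A\chi q^{-1/2},v\cdot\nabla_t]\rho,\\
F_4&=-\mu^{-2}[A\chi,v\cdot\nabla_t]d-A\chi\tfrac{\gamma\mu p}q\det\tau .
\end{aligned}
$$
For a smooth solution we split
$$
\dot E=\mathcal L+NL+NL_=+QL+ONL\tag{3.4}
$$
into the following parts.

- $\mathcal L$ is the derivative of $\int Q(W)\,d\xi$ computed with $\mathcal N=0$.
- $NL$ is the contribution of $F_1,\dots,F_4$.
- $NL_=$ is the contribution of $\mathcal N$ on $\Omega_0$.
- $QL$ is the contribution of the remaining terms of (3.3) to the diagonal part of (2.2), plus the derivative of the cubic part of $E$.
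- $ONL$ is the contribution of those terms to the cross term of (2.2).

**Proposition 3.3 (Control of errors).** *There are $c_3,c_4>0$ such that, at every time at which a smooth solution satisfies $X\le c_3\mu$,*
$$\mathcal L\le-c_4\mathcal D,\tag{3.5}$$
$$E\approx X^2,\qquad\mu\|\Lambda^N\mathcal U\|^2\lesssim\mathcal D,\qquad Y^2\lesssim\ell\,\mathcal D,\tag{3.6}$$
$$|NL|+|NL_=|+|QL|+|ONL|\lesssim\mu^{-1}X\,(Y^2+\mathcal D).\tag{3.7}$$

*Proof of Theorem 3.1.* First let $\nu>0$ and let the data lie in $H^\infty$. Proposition B.1 gives a smooth local solution, and $X$ is continuous in time. By (1.4) and $\theta,\Theta\ge\mu$, the terms of $\mathcal U$ that are linear in $\tau$ are bounded by $Ca|\hat\tau^\sharp|$. Also $\mu^{-2}\|d_{in}\|_{H^N}\lesssim\varepsilon+\varepsilon^2$. Hence $X(0)\lesssim\varepsilon$.

As long as $X\le c_5\mu/\ell$ with $c_5\le c_3$ small enough, Proposition 3.3 gives
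$$
\dot E+c_4\mathcal D\le C\mu^{-1}\ell X\mathcal D\le\tfrac12c_4\mathcal D .
$$
Therefore
$$
X(t)^2+\mu\int_0^t\|\Lambda^N\mathcal U\|^2dt'\lesssim\varepsilon^2 .\tag{3.8}
$$
For small $c_0$ this implies $X\le\frac12c_5\mu/\ell$. By continuity and the continuation criterion, the solution is global and (3.8) holds for all $t$. The three estimates of the theorem follow, since $\Lambda\ge e^{c_1\mu t}$ for $k\ne0$ and
$$|\hat v_2|=\langle s\rangle^{-1}|\hat v|\lesssim\langle t\rangle^{-1}\langle\eta\rangle|\hat v| .$$

All constants are independent of $\nu$. General data and the case $\nu=0$ thus follow from Proposition B.1(b) and weak lower semicontinuity. Uniqueness is Proposition B.1(c).

Finally, $|\xi_t|\lesssim\mu^{-1}\Lambda$, so for fixed $\mu$ all $\nabla_t$-derivatives of $(v,\tau)$ up to order $N$ are bounded in $L^2$. The integrable function $\|\nabla_tv\|^2+\|\tau\|^2$ then has a bounded derivative, so it tends to zero. Interpolation gives the convergence in $L^\infty$. ∎

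It remains to prove Proposition 3.3.

### 3.1. Linear estimates

Proposition 2.1 and Lemma 3.2(b) give
$$
\mathcal L\le-\int\Big(hQ(W)+c_2\mu|W|_*^2-C_2c_1\mu\mathbf 1_{k\ne0}Q(W)\Big)d\xi-\nu\|\sqrt{pq}\,U\|^2 .
$$
For $k\neq0$ we have $Q(W)\approx|W|_*^2$, with constants depending only on $K$. We fix $c_1$ so small that the third term is at most half of the second. This proves (3.5).

### 3.2. Recovery of the stress

Let $P=|\widehat{\det\tau}|$. We claim that
$$
\mathcal U\lesssim|w|_*+\mu^{-1}\Big(\frac{|\xi_t|}a+\frac1\Theta\Big)P .\tag{3.9}
$$

On $\Omega_1$ we have $a|\hat v|\approx|w_1|$, and the formula for $\hat g$ gives $|\hat g_1|+\theta^{-1}|\hat g_2|\lesssim|w|$. Insert this in (1.7), and use $|(T_s\xi_t)_1|\lesssim\sqrt q$, $|(T_s\xi_t)_2|\lesssim\mu\sqrt q$ and $\mu\le\theta$. We obtain
$$
|\hat\tau_{11}|\lesssim|w|+\theta^{-2}P,\qquad|\hat\tau_{12}|\lesssim\theta|w|+\theta^{-1}P,\qquad|\hat\tau_{22}|\lesssim\mu\theta|w|+P .
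$$
Since $\theta^{-2}\lesssim\mu^{-1}|\xi_t|/a$, (3.9) follows.

On $\Omega_0$ we have $a\approx1$ and $\theta=\mu$. The definition of $w$ gives
$$
|\hat\tau_{11}|+\mu^{-1}|\hat\tau_{12}|+\mu^{-2}|\hat d|\lesssim|w|_*,\qquad|\hat\tau_{22}|\lesssim\mu^2|w|_*+P .
$$
As $|\eta|\le\mu^{-1}$, also $|\hat g_1|\lesssim|w|_*$ and $\mu^{-1}|\hat g_2|+|\hat\rho|\lesssim|w|_*+\mu^{-1}|\eta|P$. This proves (3.9).

Next, with $\zeta=\xi-\xi'$,
$$
P(\xi)\lesssim\int\big(\theta(\xi')\theta(\zeta)+\mu\big)\,\mathcal U(\xi')\,\mathcal U(\zeta)\,d\xi' .
$$
Let $\Lambda_{lo}=\min(\Lambda(\xi'),\Lambda(\zeta))$. Lemma 3.2(a) and $|\xi_t|\le|\xi'_t|+|\zeta_t|$ yield
$$
\mu\Big(\frac{|\xi_t|}{a(\xi)}+\frac1{\Theta(\xi)}\Big)\lesssim1,\qquad
\frac{\theta(\xi')\theta(\zeta)}{\Theta(\xi)}\lesssim\Lambda_{lo},\qquad
\frac{|\xi_t|}{a(\xi)}\theta(\xi')\theta(\zeta)\lesssim\frac{a(\xi')+a(\zeta)}{a(\xi)}\lesssim\Lambda_{lo}.
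$$
By (3.9) and (3.1), for $j\in\{0,\frac12\}$,
$$
\|\Theta^j\Lambda^N\mathcal U\|\lesssim\big\|\Theta^j|W|_*\big\|+\mu^{-1}X\,\|\Theta^j\Lambda^N\mathcal U\| .
$$
For small $c_3$ the last term is absorbed. Together with (3.2), $a|\hat v|\lesssim|w_1|$ and $\Theta\lesssim\ell h+\mu$, this gives $X\approx\|W\|$ and the last two estimates in (3.6).

Finally, the definition of $\mathcal U$ and $\Theta\lesssim\vartheta\Lambda$ imply
$$
|\xi_t\cdot\hat\tau(\zeta)\xi'_t|\lesssim\mu^{-1}\vartheta\,\Lambda(\zeta)\,\mathcal U(\zeta)\sqrt{q(\xi)q(\xi')} .\tag{3.10}
$$
So the cubic part of $E$ is $O(\mu^{-1}X^3)$, and $E\approx X^2$ for small $c_3$.

### 3.3. Products and commutators

For a weight $\mathfrak w$ we write $f\in\mathcal O(\mathfrak w)$ if $|\hat f|\lesssim\mathfrak w\,\mathcal U$. Then
$$
\begin{aligned}
v_{\neq},\ \partial_1v,\ \mu\partial_2v,\ g_1,\ \tau_{11},\ \mu^{-2}d&\in\mathcal O(1),\\
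v_2,\ \partial_1v_2,\ g_2,\ \tau_{12},\ \mu^{-1}\tau_{22}&\in\mathcal O(\Theta),
\end{aligned}\tag{3.11}
$$
and $\mathcal O(\mu)\subset\mathcal O(\Theta)\subset\mathcal O(1)$. The operators $\partial_1$ and $\mu\partial_2$ map $\mathcal O(\mathfrak w)$ to $\mathcal O(a\mathfrak w)$.

**Lemma 3.4.** *Let $l\in\{0,1\}$, $f\in\mathcal O(a^l\Theta)$ and $f'\in\mathcal O(a^l)$. Then*
$$\|\Theta^{-1/2}\Lambda^Na^{-l}(ff')\|\lesssim XY .$$

*Proof.* Order the two input frequencies so that $\Lambda_{lo}\le\Lambda_{hi}$. Then
$$\Lambda(\xi)\le2\Lambda_{hi},\qquad a_{hi}a_{lo}/a(\xi)\lesssim\Lambda_{lo}^2,\qquad \Theta_{lo}\lesssim\Lambda_{lo}\Theta_{hi}.$$
Hence $\Lambda^Na^{-l}|\widehat{ff'}|\lesssim(\Theta\Lambda^N\mathcal U)*(\Lambda^3\mathcal U)$. Now apply (3.1) and $N\ge7$. ∎

**Lemma 3.5.** $\ \|\Theta^{-1/2}(aF_1,F_2,F_3,F_4)\|\lesssim\mu^{-1}XY$.

*Proof.* We begin with the two terms that are not commutators. Since $\partial_2v_2=-\partial_1v_1$,
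$$
\begin{aligned}
\partial_i\tau_{jm}\partial_j\partial_mv_i={}&\partial_1\tau_{11}\,\partial_1^2v_1+2\partial_1\tau_{12}\,\partial_1\partial_2v_1+\partial_1\tau_{22}\,\partial_2^2v_1\\
&+\partial_2\tau_{11}\,\partial_1^2v_2-2\partial_2\tau_{12}\,\partial_1^2v_1-\partial_2\tau_{22}\,\partial_1\partial_2v_1 .
\end{aligned}
$$
By (3.11), each summand has the form $\mu^{-1}\mathcal O(a\Theta)\cdot\mathcal O(a)$. Moreover, $\det\tau$ is a sum of products $\mathcal O(\Theta)\cdot\mathcal O(1)$, and $\mu p/q\lesssim\mu^{-1}$. Lemma 3.4 applies to both terms.

For the commutators, let $\xi'=(k',\eta')$, $\zeta=\xi-\xi'$ and $\Gamma=|k'|+\Theta(\zeta)|\eta'_t|$. Then
$$
|\hat v(\zeta)\cdot\xi'_t|\lesssim\Gamma|\hat v(\zeta)|,
$$
$$
|\xi_t\cdot\hat\tau(\zeta)\xi_t'|\le|\xi'_t\cdot\hat\tau(\zeta)\xi'_t|+|\hat g(\zeta)\cdot\xi'_t|\lesssim a(\xi')\,\Gamma\,\mathcal U(\zeta).
$$
For $aF_1$ we also use $a(\xi)\lesssim a(\zeta)a(\xi')$. The Fourier transform of each commutator term is therefore bounded by
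$$
\int a(\xi')^l\,|\mathcal A(\xi)-\mathcal A(\xi')|\,\Gamma\;\mathcal U^+(\zeta)\,\mathcal U^+(\xi')\,d\xi',\tag{3.12}
$$
with $(\mathcal A,l)$ as in Lemma 3.2(c). Since $k'=0$ for $|\xi'|<1$, Lemma 3.2(a) gives
$$
\Gamma\lesssim\min(1,|\xi'|)\,\min\big(\Lambda(\zeta)b(\xi'),\ \mu^{-1}\Theta(\zeta)\Lambda(\xi')\big).
$$
The first factor allows us to replace $\mathcal U^+(\xi')$ by $\mathcal U(\xi')$.

**Transport term:** $\Lambda(\zeta)\le2\Lambda(\xi')$. The first bound on $\Gamma$ and Lemma 3.2(c) show that this part of (3.12) is at most
$$C\mu^{-1}(\Theta\Lambda^N\mathcal U)*(\Lambda^3\mathcal U^+).$$

**Reaction term:** $\Lambda(\zeta)>2\Lambda(\xi')$. Here $|\zeta|\ge1$, so $\mathcal U^+(\zeta)\le2\mathcal U(\zeta)$. Also $|\mathcal A(\xi)|+|\mathcal A(\xi')|\lesssim\Lambda(\zeta)^N$. By the second bound on $\Gamma$, this part is at most
$$C\mu^{-1}(\Theta\Lambda^N\mathcal U)*(\Lambda^2\mathcal U).$$

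In both cases (3.1) completes the estimate. ∎

The Cauchy–Schwarz inequality, (3.2) and Lemma 3.5 give $|NL|\lesssim\mu^{-1}XY^2$.

### 3.4. Nonlinear terms with an $x$-average

On $\Omega_0$ the outer derivatives $\partial_2$ in (1.11) are bounded by $\langle\eta\rangle\lesssim\mu^{-1}$. By (3.11), each of
$$\frac{\langle\eta\rangle}{|\eta|}\mathcal N_1,\qquad\mathcal N_2,\qquad\mathcal N_3,\qquad\mathcal N_4$$
is a sum of products $\mathcal O(\Theta)\cdot\mathcal O(1)$, multiplied by symbols of size at most $C\mu^{-1}$. The cross term in (2.4) contains the factor $\eta$, so
$$
|NL_=|\lesssim\int_{\Omega_0}|W|_*\,A\Big(\frac{\langle\eta\rangle}{|\eta|}|\mathcal N_1|+|\mathcal N_2|+|\mathcal N_3|+|\mathcal N_4|\Big)d\xi\lesssim\mu^{-1}XY^2
$$
by (3.2) and Lemma 3.4.

### 3.5. The quasilinear term

The transport terms for $Z$, $R$ and $S$ integrate to zero. Hence
$$
QL=-2\int T_s\nabla_tU\cdot\nabla_t(v\cdot\nabla_tU)-2\int\tau\nabla_tU\cdot\nabla_tZ+\frac d{dt}\int\tau\nabla_tU\cdot\nabla_tU .
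$$
We have $D\nabla_tU=\nabla_tDU-(L+\nabla_tv)^\top\nabla_tU$. The last term cancels the stretching terms of the stress equation, so that
$$
D(T\nabla_tU\cdot\nabla_tU)=-\mu(T-\gamma\mu^2I)\nabla_tU\cdot\nabla_tU+2T\nabla_tU\cdot\nabla_tDU .\tag{3.13}
$$
The same identity holds with $(D,T)$ replaced by $(\partial_t,T_s)$. Subtracting the two and integrating, we find
$$
QL=\int\tau\nabla_tU\cdot\nabla_t\big(2(DU-Z)-\mu U\big),
$$
where, by (1.8) and (3.3),
$$
DU-Z=\big(\dot A/A-\sigma-\nu p\big)U+F_1 .
$$

From (3.10) and (3.1),
$$
\Big|\int\tau\nabla_tU\cdot\nabla_tf\Big|\lesssim\mu^{-1}XY\,\|\Theta^{-1/2}\sqrt q\,f\| .
$$
Since $|\dot A/A|+|\sigma|+\mu\lesssim\Theta$, Lemma 3.5 bounds the terms without $\nu$ by
$$C\mu^{-1}XY(Y+\mu^{-1}XY)\lesssim\mu^{-1}XY^2.$$
For the viscous term, note that $p\ge1$ on the support of $\hat U$. Thus
$$\vartheta\sqrt{p(\xi')}\le\vartheta\sqrt{p(\xi)}+\vartheta|\zeta_t|\lesssim\Lambda(\zeta)\sqrt{p(\xi)} .$$
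By (3.10), the viscous term is at most $C\mu^{-1}X\,\nu\|\sqrt{pq}\,U\|^2\le C\mu^{-1}X\mathcal D$.

### 3.6. Other nonlinear terms

The symbols $m$ and $r$ are real, even and bounded. After integration by parts,
$$
\tfrac12ONL=-\langle v\cdot\nabla_tU,mZ-rR\rangle+\langle v\cdot\nabla_t(mU),Z\rangle-\langle v\cdot\nabla_t(rU),R\rangle-\int\tau\nabla_t(mU)\cdot\nabla_tU .
$$
Since $\|v_1\|_{L^\infty}\lesssim X$ and $\|v_2\|_{L^\infty}\lesssim\vartheta X$, we have $\|v\cdot\nabla_tf\|\lesssim\mu^{-1}\vartheta X\|\sqrt q\,f\|$. With (3.10) for the last term,
$$
|ONL|\lesssim\mu^{-1}X\,\vartheta\|\chi W\|^2\lesssim\mu^{-1}XY^2 .
$$
This proves (3.7), and with it Proposition 3.3 and Theorem 3.1. ∎

## 4. Optimality of the Exponent

*Proof of Theorem 1.2(1).* For $t\ge t'\geq 0$ let $\Phi^{t'}$ solve $D\Phi^{t'}=(L+\nabla_tv)\Phi^{t'}$ with $\Phi^{t'}=I$ at $t=t'$. Duhamel's formula gives the classical integral form of the model,
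$$
T=e^{-\mu t}\,\Phi^0T_s(\Phi^0)^\top+\gamma\mu^3\int_0^te^{-\mu(t-t')}\Phi^{t'}(\Phi^{t'})^\top dt' .\tag{4.1}
$$
Thus $T=\int B\otimes B\,d\mathfrak m_t$, where $B$ runs through the columns of $\Phi^0T_s^{1/2}$ and of the $\Phi^{t'}$. The measure $\mathfrak m_t$ consists of the weights in (4.1) and has bounded mass.

Each $B$ is divergence free, because $\nabla_t\cdot B$ is transported. Write $B=\bar B+\tilde B$, where $\bar B$ is the value for $v=0$. It is constant in space and bounded for $t\le1$. Then
$$
Dv+v_2e_1+\nabla_t\pi=\nu\Delta_tv+\int B\cdot\nabla_t\tilde B\,d\mathfrak m_t,\qquad D\tilde B=L\tilde B+B\cdot\nabla_tv .
$$
Let $\nu>0$ and $\mathcal G=\|v\|_{H^7}^2+\int\|\tilde B\|_{H^7}^2d\mathfrak m_t$. As for MHD, the top order terms containing $B\cdot\nabla_t$ cancel in $\dot{\mathcal G}$. The weights decrease in time, and each new field enters with $\tilde B=0$. Hence $\dot{\mathcal G}\lesssim\mathcal G+\mathcal G^{3/2}$ on $[0,1]$, uniformly in $\mu$ and $\nu$. For $\varepsilon\le\varepsilon_0$ the solution therefore exists on $[0,1]$, with
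$$\|(v,\tau)\|_{H^7}+\|\partial_tv\|_{H^5}\lesssim\varepsilon .$$
By Proposition B.1(b), the same holds for $\nu=0$.

Initially $\partial_1v_2=\varepsilon$ at the origin. Along the trajectory starting there, $\partial_1v_2\ge\varepsilon/2$ up to a time $t_*=t_*(K)$. Moreover $\Phi^{t'}=I+(t-t')L+O(\varepsilon)$, so $D\Phi^0_{21}=\partial_1v_2+O(\varepsilon^2)$. For small $\varepsilon_0$ this gives $\Phi^0_{21}(t_*)\ge\varepsilon t_*/4$.

Since $T_s\ge\gamma\,(1,\mu)\otimes(1,\mu)$, formula (4.1) yields, on this trajectory,
$$
\mathsf C_{22}(t_*)\ge e^{-\mu t_*}\Big(1+\frac{t_*\varepsilon}{4\mu}-C\varepsilon\Big)^2+(1-e^{-\mu t_*})(1-C\varepsilon).
$$
For small $\mu_0$ the right side is at least $(1+c\varepsilon/\mu)^2$. ∎

*Proof of Theorem 1.2(2).* We apply Theorem 3.1 with $N=7$, so that $X\lesssim\varepsilon$. Let $\Sigma=\{k=1,\ |\eta|\le1\}$ and $t\le\mu^{-1}$. There $q\approx1$ and $p\approx\langle t\rangle^2$.

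On $\Sigma$, every term of (1.9) is a bounded symbol applied to a product of two factors whose Fourier transforms are $O(\mu^{-1}\Theta\Lambda^2\mathcal U^+)$ and $O(\Lambda^2\mathcal U^+)$. This follows from (3.11) as in Lemma 3.5. Hence $\|\mathcal N\|_{L^2(\Sigma)}\lesssim\mu^{-1}\vartheta\varepsilon^2$. If $w^{lin}$ is the linear solution with the same data, Proposition 2.1 and Duhamel's formula give
$$
\|w-w^{lin}\|_{L^2(\Sigma)}\lesssim\mu^{-1}\ell\varepsilon^2\le c\,\varepsilon .\tag{4.2}
$$

We have $w_3^{lin}=0$ and $\nu=0$. By (2.3), the form $Q_1=|w_1|^2+|w_2|^2+2m\Re(\bar uw_2)$ satisfies $|\dot Q_1|\lesssim(\mu+\langle s\rangle^{-2})Q_1$ along $w^{lin}$. Therefore
$$\|(w_1^{lin},w_2^{lin})\|_{L^2(\Sigma)}\approx\varepsilon\qquad\text{on }[0,\mu^{-1}].$$
Integrating the second identity in (2.3) gives
$$
\Big|\int_{1/(2\mu)}^{1/\mu}\Big(\|w_2^{lin}\|^2_{L^2(\Sigma)}-\|w_1^{lin}\|^2_{L^2(\Sigma)}\Big)dt\Big|\lesssim\varepsilon^2,
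$$
while the integral of the sum is of size $\varepsilon^2/\mu$. For small $\mu_0$ there is thus a time $t\in[\frac1{2\mu},\frac1\mu]$ with $\|w_1^{lin}\|_{L^2(\Sigma)}\gtrsim\varepsilon$. For small $c$, (4.2) gives the same bound for $w_1$. Since $\hat\omega=\sqrt{p/q}\,w_1$, the claim follows. ∎

Theorem 1.1 shows that every $\lambda>1$ is stable. Since $\operatorname{dist}\ge\sup\mathsf C_{22}-1$, part (1) with $\varepsilon$ a small fixed multiple of $\mu$ shows that no $\lambda\le1$ is stable.

## Appendix A. Construction of the Weights

We prove Lemma 3.2.

*Part (a).* We have $\theta|\xi_t|=|k|+\mu|\xi_t|$ and $\vartheta|\xi_t|\lesssim(1+\mu t)|k|+|\eta|$. This gives the first chain of inequalities.

The summand $n=k$ gives $\theta\le\Theta$, and $\langle t\rangle\lesssim\langle t-\eta/n\rangle\langle\eta\rangle$ gives $\Theta\lesssim\vartheta\Lambda$. The comparison of $\Theta(\xi)$ with $\Theta(\xi')$ follows from
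$$\Lambda(k'-n,0)\lesssim\Lambda(k-n,0)\Lambda(\zeta),\qquad\langle t-\eta'/n\rangle\lesssim\langle t-\eta/n\rangle\Lambda(\zeta).$$
The last estimate follows from (2.1).

*Part (b).* Let $I_\varphi=\|\varphi\|_{L^1}$ and
$$
\Psi(s)=\int_{-\infty}^s\Big(\varphi(s')-\frac{I_\varphi}\pi\,\frac{c_1\mu}{\langle c_1\mu s'\rangle^2}\Big)ds' .
$$
Then
$$\Psi(\pm\infty)=0,\qquad|\Psi|\le I_\varphi,\qquad|\Psi'(s)|\lesssim\langle s\rangle^{-1}\langle\mu s\rangle^{-1}.$$
The equality of the two limits is what prevents a loss of derivatives between the modes $k=0$ and $k\ne0$. Put $G(\xi)=\Psi(t-\eta/k)$, with $G=0$ for $k=0$, and
$$
H(\xi)=\int_0^t\varphi(t')\,dt'-10I_\varphi e^{-c_1\mu t}+\sum_{j\in\mathbb Z}\Lambda(j,0)^{-3}G(k+j,\eta),
$$
$$
M=e^{-(C_0+1)H/2},\qquad A=M\Lambda^N .
$$
The function $H$ is bounded and even, and $|\dot H|\lesssim\Theta$. For $j\neq0$,
$$\Lambda(j,0)^{-3}\le e^{-c_1\mu t}|j|^{-3},\qquad|\partial_t\Lambda(j,0)^{-3}|\le3c_1\mu\Lambda(j,0)^{-3}.$$
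So the negative contributions of the terms $j\ne0$ to $\dot H$ total at most $10I_\varphi c_1\mu e^{-c_1\mu t}$. They are compensated by the second term of $H$, and we get
$$\dot H\ge h-I_\varphi c_1\mu\mathbf 1_{k\neq0}.$$
Together with $0\le\dot\Lambda/\Lambda\le c_1\mu\mathbf 1_{k\ne0}$, this proves (b).

*Part (c).* We first show that
$$
|f(\xi)-f(\xi')|\lesssim\frac{a(\zeta)}{\langle\mu\xi'_t\rangle}\qquad\text{for }f\in\{\chi,\ \chi\mathbf e,\ \chi aq^{-1/2},\ G\}.\tag{A.1}
$$
These symbols are bounded, so we may assume that $\langle\mu\xi_t'\rangle\ge10\,a(\zeta)$. Then $\xi,\xi'\in\Omega_1$ and $|\zeta_t|\le\frac12|\xi'_t|$. The first three cases follow from
$$|\mathbf e(\xi)-\mathbf e(\xi')|\le\frac{2|\zeta_t|}{|\xi'_t|},\qquad|a(\xi)-a(\xi')|+\big|\sqrt{q(\xi)}-\sqrt{q(\xi')}\big|\lesssim a(\zeta).$$
Regard $G=\Psi(-\eta_t/k)$ as a function of $(k,\eta_t)\in\mathbb R^2\setminus\{0\}$. It is continuous across $k=0$, and
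$$|\partial_kG|+\mu^{-1}|\partial_{\eta_t}G|\lesssim(\mu|\xi_t|)^{-1}.$$
Integration along the segment from $\xi_t'$ to $\xi_t$ proves (A.1).

The definition of $b$ gives $b\lesssim\mu^{-1}(\vartheta+\theta)\langle\mu\xi_t\rangle$. Hence (A.1) implies
$$
b(\xi')|f(\xi)-f(\xi')|\lesssim\mu^{-1}\big(\vartheta+\theta(\xi')\big)\Lambda(\zeta).\tag{A.2}
$$
Let $\xi_{(j)}=\xi+(j,0)$. We apply (A.2) to $G$ at $\xi_{(j)}$ and $\xi'_{(j)}$, and use $b(\xi')\lesssim b(\xi'_{(j)})+\Lambda(j,0)$. This yields
$$
\begin{aligned}
b(\xi')|H(\xi)-H(\xi')|&\lesssim\sum_j\Lambda(j,0)^{-3}\Big[\mu^{-1}\big(\vartheta+\theta(\xi'_{(j)})\big)\Lambda(\zeta)+\Lambda(j,0)\Big]\\
&\lesssim\mu^{-1}\Theta(\xi')\Lambda(\zeta).
\end{aligned}
$$
The same bound holds for $M$, and thus for $Mf$.

Each $\mathcal A$ has the form $Mf\,\Lambda^Na^{-l}$. For $\Lambda(\zeta)\le2\Lambda(\xi')$,
$$
|\Lambda(\xi)^N-\Lambda(\xi')^N|\lesssim\Lambda(\xi')^N\frac{\Lambda(\zeta)}{a(\xi')},\qquad a(\xi')\Big|\frac1{a(\xi)}-\frac1{a(\xi')}\Big|\lesssim\frac{\Lambda(\zeta)^2}{a(\xi')} .
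$$
Since $b/a\lesssim\mu^{-1}\Theta$, part (c) follows. ∎

## Appendix B. Local Wellposedness

Constants in this appendix may depend on all parameters and on the time interval.

**Proposition B.1.** *Let $N\ge7$.*

*(a) For $\nu>0$ and data in $H^\infty$, (1.3) has a local $H^\infty$ solution. It can be continued as long as $\|(v,\tau)\|_{W^{1,\infty}}$ stays bounded.*

*(b) Consider solutions with viscosities $\nu_n\to\nu\ge0$ that are bounded in $L^\infty([0,t_1];H^N)$ and whose data converge in $L^2$. A subsequence converges weakly-$*$ to a solution with viscosity $\nu$ and the limiting data.*

*(c) For $\nu\ge0$, solutions in $L^\infty([0,t_1];H^N)$ are unique if $T_{in}$ is uniformly positive definite.*

*Proof.* (a) The argument is standard, compare [6]. On bounded time intervals, $\nabla_t$ and $\nabla$ define equivalent norms. Viscosity absorbs the derivatives in $\nabla_t\cdot\tau$ and $(\nabla_tv)T$. The commutator and product estimates then give, for every integer $n\ge3$,
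$$
\tfrac d{dt}\|(v,\tau)\|_{H^n}^2+\nu\|\nabla_tv\|_{H^n}^2\le C_n\big(1+\|(v,\tau)\|_{W^{1,\infty}}\big)^2\|(v,\tau)\|_{H^n}^2 .
$$
The estimate also holds for the Friedrichs approximations, which yields existence and the continuation criterion.

(b) The time derivatives are bounded in $H^{N-2}$. A subsequence therefore converges in $C([0,t_1];H^{N-1}_{loc})$, which suffices to pass to the limit in (1.3).

(c) The stress equation preserves uniform positivity on bounded time intervals. Let $(\tilde v,\tilde\tau,\tilde g,\tilde\pi)$ be the difference of two solutions, and let $D$ and $T$ belong to the first one. Put
$$\mathcal F=\|(\tilde v,\tilde\tau,\tilde g)\|^2+\int T\nabla_t\tilde v_i\cdot\nabla_t\tilde v_i .$$
By (1.3) and (1.6),
$$
D\tilde v=\nu\Delta_t\tilde v+\tilde g-\nabla_t\tilde\pi+f_1,\qquad D\tilde g=\partial_j(T_{jm}\partial_m\tilde v)+f_2,\qquad D\tilde\tau=f_3,
$$
with $\|f_1\|_{H^1}+\|f_2\|+\|f_3\|+\|\nabla_t\tilde\pi\|\le C\mathcal F^{1/2}$.

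Differentiate $\mathcal F$ using (3.13). The terms coupling $\nabla_t\tilde g$ and $\nabla_t\tilde v$ cancel. Since $\nabla_t\cdot\tilde v=0$, the pressure term equals $2\int\partial_iT_{jm}\,\partial_j\tilde\pi\,\partial_m\tilde v_i$, which is $O(\mathcal F)$. After integration by parts, the viscous term is at most $C\mathcal F$ by the positivity of $T$. Hence $\dot{\mathcal F}\le C\mathcal F$, and $\mathcal F=0$. ∎
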